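\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}
\title{Quantum Ergodicity and Long-Time Molecular Dynamics\\ at Band Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nuclear motion on two linearly coupled harmonic energy surfaces, a standard model of a conical intersection. Each surface alone is integrable. Under explicit generic conditions we prove that the coupled system is quantum ergodic: almost all highly excited eigenfunctions are distributed microcanonically over both surfaces, and hence stay away from every Born-Oppenheimer product state. Mixed states relax to equilibrium, and Landau-Zener surface hopping gives the correct time averages uniformly over arbitrarily long times. There is no disorder, no heat bath and no ergodic hypothesis. Interference between different hopping histories is excluded by means of the Ax-Schanuel theorem.
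\end{abstract}

\section{Introduction}

In the Born-Oppenheimer picture the electrons of a molecule occupy one energy band, and this band serves as the potential for the nuclei. The small parameter $\eps$ is the square root of the ratio of electronic to nuclear mass. Spohn and Teufel \cite{ST} justified the picture for general wave functions, on bounded time intervals and until the nuclei first reach a band crossing.

A bound molecule, however, returns to the crossing region again and again. Statistical theories of molecular dynamics assume that it then forgets everything but its energy, so that all accessible bands and vibrations are populated microcanonically. The usual testing ground is the vibronic coupling model \cite{KDC}. It keeps two electronic states and uses a potential matrix with quadratic diagonal entries, the \emph{diabatic surfaces}, and linear off-diagonal entries. An example on $L^2(\R^2,\C^2)$, with conical intersections at $(0,0)$ and $(0,-4)$, is
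\begin{equation}\label{ex}
H=-\frac12\Delta+\begin{pmatrix}\frac12x^2+y^2+y&x\\ x&x^2+\frac12y^2-y\end{pmatrix}.
\end{equation}
Haller, K\"oppel and Cederbaum \cite{HKC} found random matrix statistics in computed vibronic spectra. Heller \cite{He} argued that hopping between crossing surfaces is by itself enough to produce classical chaos and strongly mixed quantum levels. Our aim is to prove that such systems are indeed ergodic.

A single passage through a crossing is well understood. Conical crossings were treated by Hagedorn \cite{Ha} and by Fermanian Kammerer and G\'erard \cite{FG}, and avoided crossings of width $\sqrt\eps$ by Hagedorn and Joye \cite{HJ}. Surface hopping, which goes back to Tully and Preston \cite{TP}, was justified by Lasser and Teufel \cite{LT} and by Fermanian Kammerer and Lasser \cite{FL}. These results concern bounded times, and interference between branches is excluded by hypothesis.

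The quantum ergodicity theorem \cite{Sh,Ze,CdV,HMR} does control infinite times, but it assumes an ergodic classical flow. Bolte and Glaser \cite{BG} extended it to separated bands. Closest to our work is the theorem of Jakobson, Safarov and Strohmaier \cite{JSS} on ray-splitting billiards, which deduces quantum ergodicity from an ergodicity hypothesis on a branching dynamics.

Our assumptions concern only the coefficients of the potential and can be checked by hand. For (\ref{ex}) we find that almost all eigenfunctions equidistribute over the two energy shells. In particular, the population of the upper Born-Oppenheimer band tends to
\begin{equation}\label{39}
\frac2\pi\arctan\frac1{\sqrt2}=0.39\ldots
\end{equation}
along a subsequence of density one. We know of no earlier Schr\"odinger operator with a polynomial potential in two or more dimensions for which quantum ergodicity has been proved.

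The mechanism is the following. At high energy a trajectory changes its surface with a probability of order one whenever it crosses the hypersurface on which the diabatic energies agree. An invariant of this random motion is a function of the actions of each surface, and this forces it to be a function of the energy. The main difficulty is to show that the quantum system adds probabilities rather than amplitudes. For this, two different histories must almost never reach the same point at the same time. There are infinitely many pairs of histories and only finitely many parameters, so a transversality argument is not available. We show instead that the flight times along any broken trajectory are linearly independent functions of its starting point. The proof rests on Ax's theorem on the transcendence of exponentials \cite{Ax}.

Section 2 states the results. Section 3 describes the hopping process and gives examples. All proofs are completed in Section 4.

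\section{Main results}

Let $n\ge2$ and
\[
V_j(X)=\tfrac12(X-X_j)\cdot K_j(X-X_j)+v_j,\qquad j=1,2,
\]
with positive definite matrices $K_j$. We assume that $D:=V_1-V_2$ takes both signs and call $S:=\{D=0\}$ the \emph{seam}. On $L^2(\R^n,\C^2)$ we consider
\begin{equation}\label{H}
H^\eps=-\frac{\eps^2}2\Delta+\diag(V_1,V_2)+\sqrt\eps\,W(X)+\eps W_0 .
\end{equation}
Here $W$ is a Hermitian matrix with affine entries and $W_0$ is a constant Hermitian matrix. The coupling is $c:=W_{12}$. The operator $H^\eps$ is self-adjoint on the domain of the harmonic oscillator and has discrete spectrum. We put $U(t)=e^{-itH^\eps/\eps}$. The fibered projection onto the upper eigenvalue of the potential matrix is denoted by $P_+$.

Let $e_a$ and $f_b$ be orthonormal eigenvectors of $K_1$ and $K_2$, the \emph{normal modes}, with eigenvalues $\omega_a^2$ and $\varpi_b^2$. We make three assumptions.
\begin{itemize}
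\item[\bf R] \emph{The frequencies $\omega_1,\dots,\omega_n$ are linearly independent over $\mathbb Q$, and so are $\varpi_1,\dots,\varpi_n$.}
\item[\bf N] \emph{None of the affine functions $c$, $e_a\cdot\nabla D$, $f_b\cdot\nabla D$ vanishes on a subset of $S$ of positive surface measure.}
\item[\bf G] \emph{For some orthogonal decomposition $\R^n=L_1\oplus\dots\oplus L_r$, the reflections along the $2n$ normal modes generate a dense subgroup of $O(L_1)\times\dots\times O(L_r)$.}
\end{itemize}

The classical state space is $M=\R^{2n}\times\{1,2\}$ with Lebesgue measure. Its points are $w=(z,j)$ with $z=(q,p)$, and the energy is $h(w)=\frac12|p|^2+V_j(q)$. Let $\Phi_j^t$ be the Hamiltonian flow on surface $j$. Its $n$-dimensional invariant tori project to boxes in configuration space. We work in an open energy interval $I\subset(\max_jv_j,\infty)$ in which all of them reach the seam.
\begin{itemize}
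\item[\bf C] \emph{For both surfaces, $D$ takes both signs on the box of every such torus with energy in $I$.}
\end{itemize}

For a $2\times2$ matrix symbol $a\in C_{\rm b}^\infty(\R^{2n})$ let $a^{\rm W}=a^{{\rm W},\eps}$ be its semiclassical Weyl quantization. Diagonal symbols are identified with functions on $M$. The microcanonical average is
\[
\langle a\rangle_E=\frac{\sum_j\int a_{jj}(z)\,\delta(h(z,j)-E)\,dz}{\sum_j\int\delta(h(z,j)-E)\,dz}.
\]

\medskip\noindent\emph{(i) The limit of small $\eps$}\smallskip

In this part we assume {\bf R}, {\bf N}, {\bf G}, {\bf C} and fix a compact interval $J\subset I$. It contains of the order of $\eps^{-n}$ eigenvalues.

\begin{theorem}\label{QE}
For any orthonormal eigenbases $H^\eps\psi_k=E_k\psi_k$ and every matrix symbol $a\in C_{\rm b}^\infty$,
\begin{equation}\label{var}
\lim_{\eps\to0}\ \eps^n\sum_{E_k\in J}\big|\langle\psi_k,a^{\rm W}\psi_k\rangle-\langle a\rangle_{E_k}\big|^2=0 .
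\end{equation}
\end{theorem}

To describe the dynamics, put $\alpha(z)=p\cdot\nabla D(q)$ and $\Sigma=\{z:D(q)=0,\ \alpha(z)\ne0\}$. The \emph{hopping process} $Z_t$ on $M$ follows $\Phi^t_j$. At a point $z\in\Sigma$ it keeps the index $j$ with the Landau-Zener probability
\begin{equation}\label{LZ}
\exp\big(-2\pi|c(q)|^2/|\alpha(z)|\big)
\end{equation}
and otherwise changes it. The process conserves $h$. We write $\cP^ta(w)=\mathbb E_w\,a(Z_t)$.

For a Schwartz function $u$ let
\[
T_zu(X)=\eps^{-n/4}e^{ip\cdot(X-q)/\eps}\,u\big((X-q)/\sqrt\eps\big).
\]
Fix $u$ with $\|u\|=1$. For $w=(z,j)$ let $\psi_w$ have $T_zu$ as its $j$-th component and $0$ as the other.

\begin{theorem}\label{dyn}
Let $a\in C^\infty_{\rm b}$ be diagonal.

{\rm(a)} Let $\kappa<\infty$, and let $\rho$ range over all density matrices with $\rho=1_J(H^\eps)\rho$ and $\Tr\rho^2\le\kappa\eps^n$. Then
\[
\lim_{\eps\to0,\;T\to\infty}\ \sup_\rho\ \frac1T\int_0^T\Big|\Tr\big(U(t)\rho\,U(t)^*a^{\rm W}\big)-\Tr\big(\rho\,\langle a\rangle_{H^\eps}\big)\Big|^2dt=0,
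\]
with no relation required between $\eps$ and $T$.

{\rm(b)} For wave packets,
\[
\lim_{\eps\to0}\int_{h(w)\in J}\ \sup_{T\ge1}\left|\frac1T\int_0^T\Big(\langle U(t)\psi_w,a^{\rm W}U(t)\psi_w\rangle-\cP^ta(w)\Big)dt\right|^2dw=0 .
\]
\end{theorem}

Thus, for time averages, surface hopping breaks down neither at the Ehrenfest time nor later. Theorem \ref{QE} also reaches into the regime where the bands decouple adiabatically. Let $\|B\|_\eps^2=(2\pi\eps)^n\Tr B^*B$.

\begin{corollary}\label{adia}
There is a function $L(\eps)\to\infty$ with the following property. If $c$ is replaced by $L(\eps)c$, then (\ref{var}) holds for all $a\in C_{\rm c}^\infty$, although
\[
\lim_{\eps\to0}\big\|[P_+,U(t)]\,1_J(H^\eps)\big\|_\eps=0\qquad\text{for every }t.
\]
\end{corollary}

So decoupling on every bounded time interval does not imply that the eigenfunctions belong to single bands.

\medskip\noindent\emph{(ii) A fixed Hamiltonian at high energy}\smallskip

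Let $Q_j(X)=\frac12X\cdot K_jX$ with $K_1-K_2$ indefinite, let $W$ be linear, and let
\[
H=-\tfrac12\Delta+\diag(Q_1,Q_2)+W(X)+W_0 .
\]
Let $H\psi_k=\lambda_k\psi_k$ be an orthonormal eigenbasis, in increasing order. For $\lambda_k>0$ put $\Psi_k(X)=\lambda_k^{n/4}\psi_k(\sqrt{\lambda_k}\,X)$.

\begin{theorem}\label{fixed}
Assume {\bf R}, {\bf N}, {\bf G} for $V_j=Q_j$. These conditions hold for (\ref{ex}) and for almost every choice of the coefficients. Then, along a subsequence of density one,
\[
\langle\Psi_k,a^{{\rm W},1/\lambda_k}\Psi_k\rangle\to\langle a\rangle_1\qquad\text{for all matrix symbols }a\in C_{\rm c}^\infty,
\]
and
\begin{equation}\label{pop}
\|P_+\psi_k\|^2\to\frac{\vol\{\max(Q_1,Q_2)\le1\}}{\vol\{Q_1\le1\}+\vol\{Q_2\le1\}}\in\big(0,\tfrac12\big).
\end{equation}
\end{theorem}

A Born-Oppenheimer product state lies in the range of $P_+$ or of $1-P_+$. By (\ref{pop}), almost all eigenfunctions keep a fixed distance from every such state.

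We point out the limits of these results. Harmonicity of the surfaces is used in an essential way. We obtain no rates, and we do not exclude exceptional eigenfunctions of density zero. An $\eps$-independent conical intersection at fixed energy, where mixing should take times of order $\eps^{-1/2}$, is not covered.

\section{Semiclassics for two crossing bands}

We first construct the hopping process. Both flows are transversal to $\Sigma$. Locally, the map $(z,s)\mapsto\Phi_j^sz$ carries $d\nu\,ds$ to Lebesgue measure, where the flux measure
\[
d\nu=|\alpha|\,|\nabla D|^{-1}\,dS(q)\,dp
\]
does not depend on $j$. It is finite on bounded energy ranges. Hence the first return map $R_j$ of $\Phi_j$ to $\Sigma$ is defined almost everywhere and preserves $\nu$.

The hopping probabilities form a doubly stochastic matrix, so the Markov chain of successive crossings preserves $\nu$ on $\Sigma\times\{1,2\}$. By the ergodic theorem its flight times almost surely have infinite sum. The process $Z_t$ is the suspension of this chain, and is the unperturbed flow on orbits that miss $\Sigma$. It therefore preserves Lebesgue measure, and $\cP^t$ is a strongly continuous contraction semigroup on $L^2(M)$.

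A \emph{history} is a possible path of $Z$ on a bounded time interval with finitely many crossings. Only countably many compositions of $R_1$ and $R_2$ occur. So for almost every $w$, no history from $w$ meets a prescribed $\nu$-null set, or lies in a prescribed null subset of $M$ at a prescribed time. The set $\{D=\alpha=0\}$ has codimension at least two, so the orbits through it form a null set. Using {\bf N}, we conclude that for almost every $w$ all histories cross the seam transversally and have positive probability.

A \emph{chain} consists of points $z_0,\dots,z_m\in\Sigma$ and nonzero times $t_k$ of either sign such that $z_k=\Phi_{j_k}^{t_k}z_{k-1}$, where the indices $j_k$ alternate between $1$ and $2$. By the implicit function theorem, the $t_k$ and $z_k$ extend to analytic functions of $z_0$ on a small coordinate ball $\cO\subset\Sigma$. Each map $z_0\mapsto z_k$ is a local diffeomorphism of $\Sigma$.

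\begin{proposition}\label{indep}
Assume {\bf R} and {\bf N}. For every chain the functions $1,t_1,\dots,t_m$ are linearly independent on $\cO$. Consequently, for almost every $w$, distinct histories from $w$ on the same time interval have distinct endpoints in $M$.
\end{proposition}

\begin{proposition}\label{mix}
Assume {\bf R}, {\bf N}, {\bf G}, {\bf C}. If $b\in L^2(\{h\in I\})$ is orthogonal to all functions of $h$, then
\[
\lim_{T\to\infty}\frac1T\int_0^T|\langle b,\cP^tb\rangle|^2\,dt=0 .
\]
\end{proposition}

\begin{proposition}\label{prop}
Assume {\bf R} and {\bf N}, and let $t>0$. For almost every $w$ and every diagonal $a\in C_{\rm b}^\infty$,
\[
\lim_{\eps\to0}\langle U(t)\psi_w,a^{\rm W}U(t)\psi_w\rangle=\cP^ta(w).
\]
\end{proposition}

The assumptions are easy to verify in the usual examples.

\medskip\noindent\emph{(i) Parallel or rotated modes.} If $K_1$ and $K_2$ have the same normal modes, {\bf G} holds with $r=n$.

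Suppose instead that all $e_a\cdot f_b\ne0$ and that the angle between $e_1$ and $f_1$ is an irrational multiple of $\pi$. This is the case for almost all $K_1,K_2$. Then {\bf G} holds with $r=1$, by the following classical argument, cf.\ \cite{EP}. The closed group contains $SO(L)$ for $L={\rm span}(e_1,f_1)$. Suppose it contains $SO(L)$ for some proper subspace $L\ni e_1,f_1$. Some $f_b$ lies outside $L$, and it is not orthogonal to $L$. Then $SO(L)$ and its conjugate by the reflection along $f_b$ generate $SO(L+\R f_b)$. By induction we obtain $SO(n)$, and hence $O(n)$.

\medskip\noindent\emph{(ii) Concentric wells.} Let $V_j=Q_j$. Every box contains a neighborhood of the origin, so {\bf C} holds with $I=(0,\infty)$. Let $K_1-K_2$ be invertible. For $n\ge3$ the cone $S$ is irreducible, and {\bf N} holds whenever $c\not\equiv0$. For $n=2$ the seam consists of two lines. Then {\bf N} says that neither line is a normal mode axis or is contained in $\{c=0\}$. Thus all assumptions hold for almost all coefficients.

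In (\ref{ex}) the modes are parallel, the frequencies are $1$ and $\sqrt2$, the seam is $y=\pm x$, and $c=x$. The area of the intersection of the two ellipses in (\ref{pop}) gives (\ref{39}).

\medskip\noindent\emph{(iii) Displaced wells.} Let $K_1=K_2$, and let $X_1-X_2$ have a nonzero component along every mode. Then $D$ is affine, and {\bf N} holds unless $c$ vanishes on the hyperplane $S$. On a box of energy $E$ the oscillation of $D$ is at least a constant times $\sqrt{E-v_j}$. So {\bf C} holds at all sufficiently large energies.

\section{Proofs}

We use the normal coordinates $x_a=e_a\cdot(q-X_1)$, $p_a=e_a\cdot p$ and $y_b=f_b\cdot(q-X_2)$. Assumption {\bf N} implies:
\begin{equation}\label{Np}
\text{no $x_a$ or $y_b$ is constant on a subset of $S$ of positive measure.}
\end{equation}
Otherwise $S$ would contain a hyperplane orthogonal to one mode, and the derivative of $D$ along another mode of the same surface would vanish on it.

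\subsection{Independence of the flight times}

Let $g_1,\dots,g_N$ be complex-valued analytic functions on a ball with coordinates $s_1,\dots,s_d$, and let them be linearly independent over $\mathbb Q$ modulo constants. Ax's theorem \cite[Theorem 3]{Ax} states that
\[
\trdeg_\C\C(g_1,\dots,g_N,e^{g_1},\dots,e^{g_N})\ge N+{\rm rank}(\partial g_i/\partial s_l).
\]
Adjoin to the $g_i$ constant multiples of $s_1,\dots,s_d$. If each constant avoids a countable set, the enlarged family is still independent, and its rank is $d$. Applying the theorem and discarding the $d$ new exponentials gives
\begin{equation}\label{ax}
\trdeg_\C\C(s,g,e^g)\ge N+d .
\end{equation}

Write $\Phi_1^t=\Theta_1(t\omega)$, where the torus action $\Theta_1(\theta)$ is
\[
(x_a,p_a)\mapsto\big(x_a\cos\theta_a+\omega_a^{-1}p_a\sin\theta_a,\ p_a\cos\theta_a-\omega_ax_a\sin\theta_a\big).
\]
In the variables $\zeta_a=e^{i\theta_a}$ this is an algebraic action of $(\C^*)^n$ on $\C^{2n}$. Define $\Theta_2$ in the same way. The generators of the two actions are
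\[
\Xi_a=(\omega_a^{-1}p_ae_a,\,-\omega_ax_ae_a),\qquad \Xi_b'=\big(\varpi_b^{-1}(f_b\cdot p)f_b,\,-\varpi_by_bf_b\big).
\]
We prove the first assertion of Proposition \ref{indep} by induction on $m$. By symmetry we may take $j_1=1$.

\medskip\noindent\emph{Step 1: a single flight.} Suppose $t_1$ is constant. Differentiating $D(q_1)=0$ with respect to the initial momentum gives $\sin(\omega_at_1)\,e_a\cdot\nabla D(q_1)=0$ for all $a$. By {\bf R} one of the sines is nonzero. Since $q_1$ covers an open piece of $S$, this contradicts {\bf N}.

\medskip\noindent\emph{Step 2: a linear relation forces a degeneracy.} Let $m\ge2$, and suppose that $\sum_k\gamma_kt_k$ is constant for some real vector $\gamma\ne0$. By the induction hypothesis, $\gamma_1\ne0$ and $\gamma$ is unique up to a factor.

Let $\omega^k$ be the frequency vector of the $k$-th flight, and put $\theta^k=t_k\omega^k$ and $\zeta^k=e^{i\theta^k}$. Let $\Lambda$ be the lattice of all $\ell\in\mathbb Z^{nm}$ for which $\sum_k\ell^k\cdot\theta^k$ is constant, and let $\sigma$ be its rank. For $\ell\in\Lambda$ the vector $(\ell^k\cdot\omega^k)_k$ is a multiple of $\gamma$. If $\ell^1=0$, this multiple is zero, and then $\ell=0$ by {\bf R}. Hence $\xi\mapsto\xi^1$ is injective on $\Lambda\otimes\R$, and there is a constant matrix $\mathsf M$ with
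\begin{equation}\label{M}
\xi^2=\mathsf M\xi^1\qquad\text{for all }\xi\in\Lambda\otimes\R .
\end{equation}

Let $\mathcal Y$ be the Zariski closure of the image of $\cO$ under $(z_0,\zeta^1,\dots,\zeta^m)$ in $\C^{2n}\times(\C^*)^{nm}$. It is irreducible, since the map is analytic. Apply (\ref{ax}) with $d=2n-1$ to $nm-\sigma$ independent functions among the $i\theta^k_a$. All of these are affine in $t_2,\dots,t_m$. Therefore
\[
\dim\mathcal Y\ge(nm-\sigma)+(2n-1)-(m-1),
\]
that is, $\mathcal Y$ has codimension at most $m+\sigma$.

On the ambient space define $z_k=\Theta_{j_k}(\theta^k)z_{k-1}$ and $D_k=D(q_k)$. The functions $D_0,\dots,D_m$ vanish on $\mathcal Y$, and the $\sigma$ characters $\zeta^\ell$ given by a basis of $\Lambda$ are constant on it. These are $m+\sigma+1$ functions, so their differentials are linearly dependent at every point of $\mathcal Y$.

At a real chain the $dD_k$ alone are independent. Indeed $dD_0\neq0$, the function $D_k$ does not depend on $\theta^l$ for $l>k$, and its derivative in $\theta^k$ along $\omega^k$ is $\alpha(z_k)\ne0$. So for each chain in $\cO$ there are $0\ne\xi\in\Lambda\otimes\R$ and real numbers $\mu_k$ with
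\begin{equation}\label{con}
\sum_{k=1}^m\xi^k\cdot d\theta^k=\sum_{k=0}^m\mu_k\,dD_k .
\end{equation}

\medskip\noindent\emph{Step 3: reduction to the first flight.} Evaluate (\ref{con}) on two variations. In the first we increase $\theta_a^1$ and move $z_0$ so that $z_1$ stays fixed. In the second we increase $\theta^2_b$ and move $z_0$ so that $z_2$ stays fixed. With $\mathsf g$ the linear part of $\Theta_1(\theta^1)$, we obtain
\[
\xi_a^1=-\mu_0\,dD(z_0)\Xi_a(z_0),\qquad
\xi_b^2=-\mu_0\,dD(z_0)\mathsf g^{-1}\Xi_b'(z_1)-\mu_1\,dD(z_1)\Xi_b'(z_1).
\]
Since $\xi^1\ne0$, we have $\mu_0\ne0$.

From now on write $z_0=(q,p)$, $z_1=(q',p')$, $\theta=\theta^1$, $\zeta=\zeta^1$, $u_a=e_a\cdot\nabla D(q)$ and $u'=\nabla D(q')$. Primed coordinates refer to $z_1$. By (\ref{M}), the two vectors with components
\begin{align*}
A_b&=\sum_au_a(e_a\cdot f_b)\Big[(f_b\cdot p')\cos\theta_a+\frac{\varpi_b^2y_b'}{\omega_a}\sin\theta_a\Big]-\sum_a\frac{\varpi_b\mathsf M_{ba}}{\omega_a}\,u_ap_a,\\
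B_b&=(f_b\cdot p')(f_b\cdot u')
\end{align*}
satisfy $A\wedge B=0$ on $\cO$. This is an algebraic identity in $(z_0,\zeta)$ alone.

By Step 1, {\bf R} and (\ref{ax}), the Zariski closure of the points $(z_0,\zeta)$ has dimension at least $n+(2n-1)-1=3n-2$. Where all $\zeta_a^2\ne1$, which is the case on a dense subset of $\cO$, we may use $(q,q',\zeta)$ as coordinates, with
\[
p_a=\omega_a\frac{x_a'-x_a\cos\theta_a}{\sin\theta_a},\qquad p'_a=\omega_a\frac{x_a'\cos\theta_a-x_a}{\sin\theta_a}.
\]
In these coordinates the closure lies in $S_\C\times S_\C\times(\C\setminus\{0,\pm1\})^n$, where $S_\C$ is the complex zero set of $D$. This variety has dimension $3n-2$, so the closure is one of its irreducible components. It follows that $A\wedge B=0$ remains true if we keep $q,q'$ fixed and vary $\zeta$ freely.

\medskip\noindent\emph{Step 4: the contradiction.} By {\bf N} and (\ref{Np}) we can fix $q,q'$, coming from a chain in $\cO$, such that all $u_a$, $f_b\cdot u'$, $x_a'$ and $y_b'$ are nonzero. Let $\zeta_1\to\infty$. Then $p$ stays bounded, and $p'$ tends to a vector $P$ with $P_1=i\omega_1x_1'$. Moreover, $2A_b/(u_1\zeta_1)$ and $B_b$ tend to
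\[
\hat A_b=(e_1\cdot f_b)\big(f_b\cdot P-i\varpi_b^2y_b'/\omega_1\big),\qquad\hat B_b=(f_b\cdot P)(f_b\cdot u').
\]
For $a\ge2$, the component $P_a$ is a nonconstant rational function of $\zeta_a$. So $\hat A\wedge\hat B=0$ for all complex $P_2,\dots,P_n$. Since $P\ne0$, we have $\hat B\ne0$, and $\hat A$ is a multiple of $\hat B$.

Suppose first that $e_1$ is a mode of surface $2$, say $f_1=e_1$. Then
\[
\hat A_1=i(\omega_1^2x_1'-\varpi_1^2y_1')/\omega_1=i(f_1\cdot u')/\omega_1\ne0,\qquad \hat A_2=0 .
\]
Choosing $P$ with $f_2\cdot P\ne0$ gives a contradiction.

Otherwise there is an index $b$ with $0<|e_1\cdot f_b|<1$, and we can choose $P$ with $f_b\cdot P=0$. Then $\hat B_b=0$ but $\hat A_b\ne0$, which is again a contradiction. This completes the induction.

\medskip\noindent\emph{Step 5: histories do not recombine.} Suppose two distinct histories from $w$ have the same endpoint. They first separate at a point $z_0\in\Sigma$. Just before they finally merge they are on different surfaces, so they merge at a point of $\Sigma$. Follow one of them forward from $z_0$ to this point and the other one backward. The hopping points form a chain with $\sum_kt_k=0$.

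All chains are covered by countably many analytic families, and $\sum_kt_k$ is nonconstant on each of them. So the possible points $z_0$ form a $\nu$-null set. For almost every $w$ no history meets this set. \qed

\subsection{Weak mixing}

By Wiener's lemma and the mean ergodic theorem, the limit in Proposition \ref{mix} equals $\sum_{\lambda\in\R}\|\Pi_\lambda b\|^4$. Here $\Pi_\lambda$ projects onto the solutions $g\in L^2(\{h\in I\})$ of $\cP^tg=e^{i\lambda t}g$. We show that such a $g$ is a function of $h$ if $\lambda=0$, and vanishes otherwise.

Invariance of the measure gives $\int\mathbb E_w|g(Z_t)-e^{i\lambda t}g(w)|^2dw=0$. Histories without a hop have positive probability. Hence the two components of $g$ satisfy $g_j\circ\Phi_j^t=e^{i\lambda t}g_j$.

Introduce mode energies $\cE^j$ and angles $\phi^j$ by $\omega_ax_a-ip_a=\sqrt{2\cE^1_a}\,e^{i\phi^1_a}$, and likewise on surface $2$. Fourier expansion and {\bf R} give
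\[
g_j=F_j(\cE^j)\,e^{ik_j\cdot\phi^j},\qquad k_1\cdot\omega=\lambda=k_2\cdot\varpi,
\]
where $g_j=0$ if there is no such integer vector $k_j$. Histories with one hop now show that
\begin{equation}\label{match}
F_1(\cE^1)e^{ik_1\cdot\phi^1}=F_2(\cE^2)e^{ik_2\cdot\phi^2}\qquad\nu\text{-almost everywhere on }\Sigma .
\end{equation}

\medskip\noindent\emph{The case $\lambda=0$.} Here $k_1=k_2=0$. Fix an energy $E\in I$ such that (\ref{match}) holds almost everywhere on $\Sigma_E=\Sigma\cap\{h=E\}$. Almost every $E$ has this property. The identities below hold almost everywhere.

For fixed $q\in S$ the momentum ranges over a sphere. The left side of (\ref{match}) is invariant under reflection of $p$ along each $e_a$, and the right side under reflection along each $f_b$. By {\bf G}, their common value is a function $F(q,\varkappa)$, where $\varkappa_i$ is the kinetic energy in $L_i$.

Each reflection preserves all $L_i$, so each mode lies in one of them. Hence $V_j=v_j+\sum_iV_{j,i}$, where $V_{j,i}$ depends only on the component of $q$ in $L_i$. Put $\mathbf V_j=(V_{j,i})_{i\le r}$. The components of $\varkappa+\mathbf V_j(q)$ are sums of mode energies of surface $j$.

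Let $\cE^*$ be any point of the open simplex $\{\cE_a>0,\ \sum_a\cE_a=E-v_1\}$. By {\bf C} and {\bf N}, the interior of its box contains a point $q^*\in S$ at which all $e_a\cdot\nabla D\ne0$. Choose $p^*$ with $\cE^1(q^*,p^*)=\cE^*$. All $p_a^*$ are nonzero, so $(q,\cE^1)$ are coordinates on $\Sigma_E$ near this point. Fixing a typical $q$ shows that near $\cE^*$ the function $F_1$ depends only on the $r$ sums of mode energies. Thus, near $(q^*,\varkappa^*)$,
\[
F_1(\cE^1)=F(q,\varkappa)=G_1\big(\varkappa+\mathbf V_1(q)\big)
\]
for some function $G_1$. Now choose a momentum with the same $\varkappa^*$ and with nonzero components along all $f_b$. The same argument gives $F(q,\varkappa)=G_2(\varkappa+\mathbf V_2(q))$ near $(q^*,\varkappa^*)$. Therefore, locally,
\[
G_1(\eta)=G_2\big(\eta-(\mathbf V_1-\mathbf V_2)(q)\big)\qquad\text{for }q\in S,\quad\sum_i\eta_i=E-v_1 .
\]

By the choice of $q^*$, the map $\mathbf V_1-\mathbf V_2$ is a submersion from $S$ to the hyperplane in $\R^r$ with coordinate sum $v_2-v_1$. So the arguments of $G_1$ and $G_2$ vary independently, and $G_1$ is locally constant. Hence $F_1$ is constant near every point of the open simplex, and therefore on the whole simplex. The same holds for $F_2$, and the two constants agree by (\ref{match}).

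\medskip\noindent\emph{The case $\lambda\ne0$.} Suppose $g\ne0$. By {\bf C} and {\bf R} almost every orbit meets $\Sigma$, so both sides of (\ref{match}) are nonzero on a set of positive measure. The map $p\mapsto-p$ preserves $\nu$ and the mode energies and reverses the angles. Dividing (\ref{match}) by its reversed version gives
\[
\prod_a\Big(\frac{\omega_ax_a-ie_a\cdot p}{\omega_ax_a+ie_a\cdot p}\Big)^{k_{1,a}}=\prod_b\Big(\frac{\varpi_by_b-if_b\cdot p}{\varpi_by_b+if_b\cdot p}\Big)^{k_{2,b}}
\]
on a set of positive measure. For $q$ in a subset of $S$ of positive measure, this is an identity of rational functions of $p$. By (\ref{Np}) we may assume that all $x_a$ and $y_b$ are nonzero there.

Take $a$ with $k_{1,a}\ne0$ and compare poles. For some $b$ we find $f_b=\pm e_a$, say $f_b=e_a$, and $\omega_a^2x_a^2=\varpi_b^2y_b^2$ on a subset of $S$ of positive measure. Since $y_b-x_a$ is constant, (\ref{Np}) forces $y_b=x_a$ and $\varpi_b=\omega_a$. But then $e_a\cdot\nabla D\equiv0$, contrary to {\bf N}. \qed

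\subsection{Propagation of wave packets}

A \emph{packet at $(z,j)$} is a family of states that equals $e^{i\vartheta(\eps)}T_zu$ in component $j$ and $0$ in the other component, up to $o(1)$ in norm. Here $\vartheta$ is real and $u$ is any Schwartz function independent of $\eps$. Its \emph{weight} is $\|u\|^2$. Packets at distinct points of $M$ are asymptotically orthogonal. A diagonal $a^{\rm W}$ acts on a packet at $w$ as multiplication by $a(w)$, up to $o(1)$.

The next lemma is a version of the result of \cite{HJ}. We include a proof adapted to (\ref{H}).

\begin{lemma}\label{pass}
Along an arc that avoids the seam, $U(t)$ transports a packet without changing its weight. At a transversal crossing it splits the packet into two, one on each surface, and divides the weight according to (\ref{LZ}).
\end{lemma}

\begin{proof}
Let $H_1,H_2$ be the diagonal entries of $H^\eps$, and let $U_1,U_2$ be their propagators. Put $D^\eps=H_1-H_2$, and write $\sqrt\eps\,c^\eps$ for the upper off-diagonal entry. We may start on surface $1$.

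Since $H_1$ is quadratic, $\varphi(t)=U_1(t)T_zu$ equals $T_{z(t)}u(t)$ up to a phase. Here $z(t)=\Phi_1^tz$ and
\[
i\partial_tu=\big(-\tfrac12\Delta_Y+\tfrac12Y\cdot K_1Y+\nabla W_{11}\cdot Y\big)u,\qquad Y=\frac{X-q(t)}{\sqrt\eps}.
\]
In particular $u(t)$ is a Schwartz function independent of $\eps$.

\smallskip\noindent\emph{Away from the seam.} Let $d(t)=D(q(t))$, and assume $|d|\ge\sqrt\eps$ on a bounded interval $[t_0,t_1]$. Define
\[
\eta=\frac{D^\eps-d}{d},\qquad\beta=\frac{\sqrt\eps\;\overline{c^\eps}\,(1-\eta)}{d},\qquad\dot\vartheta=-\frac{|c(q(t))|^2}{d},\quad\vartheta(t_0)=0 .
\]
Both $\eta$ and $\beta$ are polynomials in $Y$. Their coefficients are $O(\sqrt\eps/|d|)$, with time derivatives $O(\sqrt\eps/d^2)$. Applying $i\eps\partial_t-H^\eps$ to $e^{i\vartheta}(\varphi,\beta\varphi)$ gives $e^{i\vartheta}$ times the vector with components
\[
\frac\eps d\Big(|c(q(t))|^2-|c^\eps|^2(1-\eta)\Big)\varphi,\qquad
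\Big([i\eps\partial_t-H_1,\beta]-\eps\dot\vartheta\beta-\sqrt\eps\;\overline{c^\eps}\,\eta^2\Big)\varphi .
\]
Both have norm $O(\eps^{3/2}/d^2)$. By Duhamel's formula,
\begin{equation}\label{outer}
\big\|U(t_1-t_0)(\varphi(t_0),0)-e^{i\vartheta(t_1)}(\varphi(t_1),0)\big\|\le C\sqrt\eps\Big(\frac1{|d(t_0)|}+\frac1{|d(t_1)|}+\int_{t_0}^{t_1}\frac{dt}{d^2}\Big).
\end{equation}
This proves the first assertion. If $z\in\Sigma$ and $\tau>0$ is small, the right side of (\ref{outer}) is $O(1/R)$ on $[-\tau,-R\sqrt\eps]$ and on $[R\sqrt\eps,\tau]$, for large $R$.

\smallskip\noindent\emph{At the seam.} Let $z\in\Sigma$. For $t=\sqrt\eps s$ with $|s|\le R$, write both components of the solution as $U_1(t)T_zv(s)$. In this representation the position operator is $q(t)+\sqrt\eps\,(Y+O(t))$ on Schwartz functions. So, up to terms that are $O_R(\sqrt\eps)$ on Schwartz functions, the equation is
\begin{equation}\label{model}
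i\partial_sv=\begin{pmatrix}0&c\\ \bar c&-\alpha s-\ell(Y)\end{pmatrix}v,\qquad \ell(Y)=\nabla D(q)\cdot Y+W_{11}(q)-W_{22}(q),
\end{equation}
with $c=c(q)$ and $\alpha=\alpha(z)$. Equation (\ref{model}) preserves the Schwartz space. By Duhamel's formula it therefore describes the evolution of Schwartz data up to $O_R(\sqrt\eps)$. The same computation without coupling gives, at $t=R\sqrt\eps$ and for any Schwartz function $v_2$,
\begin{equation}\label{change}
U_1(t)T_zv_2=U_2(t)T_z\big(e^{-i(\alpha R^2/2+R\ell)}v_2\big)+O_R(\sqrt\eps).
\end{equation}

Let $G(s',s)$ be the propagator of (\ref{model}) for $\ell=0$. Put $\gamma=|c|^2/\alpha$ and
\[
\Omega(s)=\diag\big(\gamma\log|s|,\,-\tfrac12\alpha s^2-\gamma\log|s|\big).
\]
The Landau-Zener formula \cite{Zen} states that $e^{i\Omega(s')}G(s',s)e^{-i\Omega(s)}$ converges, as $s'\to\infty$ and $s\to-\infty$, to a unitary matrix $\mathsf S$ with $|\mathsf S_{11}|^2=e^{-2\pi|\gamma|}$.

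The solution of (\ref{model}) with $v(-R)=(u,0)$ satisfies $v(R)=G(R+\ell/\alpha,-R+\ell/\alpha)(u,0)$. By dominated convergence, as $R\to\infty$,
\[
v_1(R)\to\mathsf S_{11}u,\qquad e^{-i(\alpha R^2/2+R\ell+2\gamma\log R)}\,v_2(R)\to\mathsf S_{21}e^{i\ell^2/2\alpha}u
\]
in $L^2$. Both limits are Schwartz functions. Use (\ref{outer}) before the crossing. After it, use (\ref{change}) and apply (\ref{outer}) to the two limits, each on its own surface. Letting first $\eps\to0$ and then $R\to\infty$ proves the second assertion.
\end{proof}

\noindent\emph{Proof of Proposition \ref{prop}.} Some branches may cross the seam infinitely often in finite time, so the lemma cannot simply be iterated. We will discard branches that cross too rapidly.

Restrict to a bounded energy range. Let $\mathcal B_\tau\subset M$ be the set of points from which some history has at least three crossings in $[0,\tau]$. We claim that
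\begin{equation}\label{bad}
\vol\mathcal B_\tau=o(\tau^2).
\end{equation}
Along such a history, $d(t)=D(q(t))$ has a Lipschitz derivative with at least two zeros, and $\ddot d=p\cdot D''p-\nabla D\cdot\nabla V_j$. So the first crossing lies in
\[
\Sigma^\tau=\big\{z\in\Sigma:\ |\alpha|\le C\tau,\ \ |p\cdot D''p|\le C(|\nabla D|+\tau)\big\},
\]
and $\vol\mathcal B_\tau\le2\tau\,\nu(\Sigma^\tau)$.

For fixed $q$, the flux through $\{|\alpha|\le C\tau\}$ is $O(\tau^2/|\nabla D|^2)$. Hence the part of $\Sigma^\tau$ with $|\nabla D|\ge\tau^{1/4}$ has measure $O(\tau^{3/2})$. If $S$ has no singular point, the remaining part is empty for small $\tau$.

Otherwise $D$ is an indefinite quadratic form about a singular point, and $S\cap\{|\nabla D|\le s\}$ has area $O(s)$ locally. The momenta with $|p\cdot D''p|\le C\tau^{1/4}$ have measure $O(\tau^{1/8})$. The flux density is at most $C\min(1,\tau/|\nabla D|)$. So the remaining part has measure $O(\tau^{9/8}|\log\tau|)$. This proves (\ref{bad}).

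Now put $\tau=t/N$. For almost every $w$, the histories from $w$ cross transversally, avoid the seam at all rational multiples of $t$, and do not recombine (Proposition \ref{indep}). Propagate $\psi_w$ in $N$ steps. Before each step, discard the packets located in $\mathcal B_\tau$. By Lemma \ref{pass}, each remaining packet gives rise to at most four packets during the step.

At every stage the packets sit at distinct points, and their weights are the probabilities of their histories. The part discarded at time $k\tau$ therefore has asymptotic norm at most $\mathbb P_w(Z_{k\tau}\in\mathcal B_\tau)^{1/2}$. Let $r_N(w)$ be the sum of these $N$ numbers. The total discarded probability is at most $r_N^2$, and hence
\[
\limsup_{\eps\to0}\big|\langle U(t)\psi_w,a^{\rm W}U(t)\psi_w\rangle-\cP^ta(w)\big|\le C\big(r_N(w)+r_N(w)^2\big).
\]
By invariance of the measure and (\ref{bad}), $\|r_N\|_{L^2}\le N(\vol\mathcal B_{t/N})^{1/2}\to0$. So $\liminf_Nr_N(w)=0$ almost everywhere. \qed

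\subsection{Eigenfunctions and long times}

The passage from bounded to unbounded times follows the averaging arguments of \cite{Sh,Ze,CdV,Ze2}.

We use standard facts from the Weyl calculus \cite{DS}. For $b\in C_{\rm c}^\infty$ one has $\|b^{\rm W}\|_\eps=\|b\|_{L^2}$. Moreover, up to $o(1)$ in $\|\cdot\|_\eps$,
\begin{equation}\label{calc}
a^{\rm W}b^{\rm W}=(ab)^{\rm W},\qquad\chi(H^\eps)=\chi(h)^{\rm W},\qquad b^{\rm W}=(2\pi\eps)^{-n}\!\int b(w)\,|\psi_w\rangle\langle\psi_w|\,dw .
\end{equation}
Here $\chi\in C^\infty_{\rm c}(\R)$, and $b$ is diagonal in the last formula. The second formula is standard for $W=W_0=0$. The terms $W,W_0$ change $\chi(H^\eps)$ by an operator of norm $O(\sqrt\eps)$, by the Helffer-Sj\"ostrand formula, and of rank $O(\eps^{-n})$, by the min-max principle.

Write $B(t)=U(t)^*BU(t)$ and $B_T=\frac1T\int_0^TB(t)\,dt$. Suppose that $\|B-b^{\rm W}\|_\eps\to0$ for a real diagonal $b\in C_{\rm c}^\infty$. The last formula in (\ref{calc}), Proposition \ref{prop} and dominated convergence give
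\begin{equation}\label{corr}
\langle B,B(t)\rangle_\eps\to\langle b,\cP^{|t|}b\rangle .
\end{equation}

Let $\chi\in C_{\rm c}^\infty(I)$ be real and equal to $1$ on $J$. For real diagonal $a$ we apply (\ref{corr}) to
\[
B=\chi(H^\eps)\big(a^{\rm W}-\langle a\rangle_{H^\eps}\big)\chi(H^\eps),\qquad b=\chi(h)^2\big(a-\langle a\rangle_h\big).
\]
Define
\[
\delta(\eps,T)=\Big(\frac1{T^2}\int_0^T\!\!\int_0^T|\langle B(s),B(t)\rangle_\eps|^2\,ds\,dt\Big)^{1/2}.
\]
The Cauchy-Schwarz inequality and Proposition \ref{mix} yield
\begin{equation}\label{delta}
\|B_T\|_\eps^2\le\delta(\eps,T),\qquad\lim_{T\to\infty}\,\lim_{\eps\to0}\delta(\eps,T)=0 .
\end{equation}

\medskip\noindent\emph{Proof of Theorem \ref{QE}.} The operators $B$ and $B_T$ have the same diagonal elements in the eigenbasis. Hence
\[
(2\pi\eps)^n\sum_k|\langle\psi_k,B\psi_k\rangle|^2\le\|B_T\|_\eps^2 ,
\]
and (\ref{delta}) proves (\ref{var}) for diagonal $a$.

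Now let $a$ have only the entry $a_{12}$; the entry $a_{21}$ follows by taking adjoints. Inserting $\chi(H^\eps)$ and using (\ref{calc}), we may assume that $a$ has compact support. By approximation in $L^2$ we may also assume $a=Da'$ with $a'\in C_{\rm c}^\infty$. Then $a^{\rm W}=[H^\eps,(a')^{\rm W}]+O(\sqrt\eps)$ in operator norm, and the diagonal elements of the commutator vanish. \qed

\medskip\noindent\emph{Proof of Theorem \ref{dyn}.} We may take $a$ real.

(a) The difference under the integral is $\langle\tilde\rho,B(t)\rangle_\eps$, where $\tilde\rho=(2\pi\eps)^{-n}\rho$ satisfies $\|\tilde\rho\|_\eps^2\le\kappa$. On the Hilbert space with norm $\|\cdot\|_\eps$, average the rank one operators $|B(t)\rangle\langle B(t)|$ over any interval of length $T_0$. The result has Hilbert-Schmidt norm $\delta(\eps,T_0)$. So the average of $|\langle\tilde\rho,B(t)\rangle_\eps|^2$ over that interval is at most $\kappa\,\delta(\eps,T_0)$. For every $T\ge T_0$, the average over $[0,T]$ is then at most $2\kappa\,\delta(\eps,T_0)$. Now use (\ref{delta}).

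(b) Fix $T_1\ge1$. The range $1\le T\le T_1$ is handled by Proposition \ref{prop} and dominated convergence.

For $T\ge T_1$ we compare both averages with $\langle a\rangle_{h(w)}$. On $\{h\in J\}$ the classical difference is $\frac1T\int_0^T\cP^tb\,dt$. By the pointwise ergodic theorem and Proposition \ref{mix}, it tends to zero boundedly and almost everywhere. Since $\|(H^\eps-h(w))\psi_w\|=O(\sqrt\eps)$, the quantum difference is $\langle\psi_w,B_T\psi_w\rangle+o(1)$, uniformly in $T$ and in $w\in\{h\in J\}$.

We use the maximal ergodic theorem of Junge and Xu \cite{JX} in the following form. If $A\ge0$ is a Hilbert-Schmidt operator and $\mathcal U$ is conjugation by a unitary, there is an operator $A'$ with
\[
\frac1m\sum_{k<m}\mathcal U^kA\le A'\quad\text{for all }m\ge1,\qquad\|A'\|_{\rm HS}\le C\|A\|_{\rm HS},
\]
where $C$ is universal. Apply this to the positive and negative parts of $B_{T_0}$, with the time evolution by $T_0$. We obtain $A'$ with $-A'\le B_{mT_0}\le A'$ for all $m$ and $\|A'\|_\eps\le C\|B_{T_0}\|_\eps$.

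Since $\int|\psi_w\rangle\langle\psi_w|\,dw=(2\pi\eps)^n$, we have $\int\langle\psi_w,A'\psi_w\rangle^2dw\le\|A'\|_\eps^2$. For $T\ge T_0$, the operator $B_T$ is within $CT_0/T$ of some $B_{mT_0}$ in norm. Thus, for $T_1\ge T_0$,
\[
\Big\|\sup_{T\ge T_1}|\langle\psi_w,B_T\psi_w\rangle|\Big\|_{L^2(\{h\in J\})}\le C\delta(\eps,T_0)^{1/2}+CT_0/T_1 .
\]
Let $\eps\to0$, then $T_1\to\infty$, and then $T_0\to\infty$. \qed

\medskip\noindent\emph{Proof of Corollary \ref{adia}.} First replace $c$ by $Lc$ with $L$ fixed. Put $B=P_+\chi(H^\eps)$ and
\[
m_\eps(t)=\|B(t)-B\|_\eps=\big\|[P_+,U(t)]\chi(H^\eps)\big\|_\eps .
\]
Let $1_+$ be the indicator of the points $(z,j)$ at which $V_j$ is the larger potential. Then $P_+\to1_+$ locally uniformly off the seam. Approximating $b=1_+\chi(h)$ in $L^2$ by smooth functions supported off the seam, we see that (\ref{corr}) holds for this $B$ and $b$. The value of $1_+$ changes exactly when a path crosses the seam without hopping. Therefore
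\[
\lim_{\eps\to0}m_\eps(t)^2=\int\mathbb E_w|b(Z_{|t|})-b(w)|^2dw\le2|t|\int\chi(h)^2e^{-2\pi L^2|c|^2/|\alpha|}\,d\nu ,
\]
and the right side tends to zero as $L\to\infty$.

By a diagonal argument, choose $L(\eps)\to\infty$ with $L(\eps)\sqrt\eps\to0$ so slowly that $\int_0^1m_\eps\,dt\to0$ and that (\ref{var}) holds for a countable dense set of symbols in $C_{\rm c}^\infty$. Then (\ref{var}) holds for all of $C_{\rm c}^\infty$. Since $m_\eps$ is even and subadditive, $m_\eps(t)\to0$ for every $t$. \qed

\medskip\noindent\emph{Proof of Theorem \ref{fixed}.} The assumptions were verified in Section 3, where we also saw that {\bf C} holds on $(0,\infty)$. The dilation by $\sqrt\eps$ turns $\eps H$ into (\ref{H}) with $V_j=Q_j$.

For $E=\eps\lambda_k\in[1,2]$, the matrix element in the theorem is that of $a_E^{{\rm W},\eps}$ in the dilated eigenfunction, where $a_E(z)=a(z/\sqrt E)$. These operators are norm continuous in $E$, uniformly in $\eps$. By homogeneity, $\langle a_E\rangle_E=\langle a\rangle_1$. Divide $[1,2]$ into short intervals and apply Theorem \ref{QE} on each of them. This gives
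\[
\sum_{\lambda\le\lambda_k\le2\lambda}\big|\langle\Psi_k,a^{{\rm W},1/\lambda_k}\Psi_k\rangle-\langle a\rangle_1\big|^2=o(\lambda^n).
\]
The number of eigenvalues below $\lambda$ is of order $\lambda^n$. The usual diagonal extraction over a countable dense set of symbols yields the subsequence of density one.

The limit measure has mass one, so no mass escapes to infinity in phase space. Hence the matrix densities $\Psi_k\Psi_k^*$ converge, against bounded continuous functions, to $\diag(\varrho_1,\varrho_2)$. Here $\varrho_j=C(1-Q_j)^{n/2-1}$ on $\{Q_j<1\}$ and $\varrho_j=0$ elsewhere, with the same constant $C$ for both $j$.

Off the null set $S$, the projections $P_+(\sqrt{\lambda_k}X)$ converge locally uniformly to $\diag(1_{D>0},1_{D<0})$. Therefore $\|P_+\psi_k\|^2$ tends to $\int_{D>0}\varrho_1+\int_{D<0}\varrho_2$. Integration in polar coordinates gives (\ref{pop}). \qed

\begin{thebibliography}{99}
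\bibitem{Ax} J.~Ax, On Schanuel's conjectures, Ann.\ of Math.\ 93 (1971).
\bibitem{BG} J.~Bolte, R.~Glaser, A semiclassical Egorov theorem and quantum ergodicity for matrix valued operators, Commun.\ Math.\ Phys.\ 247 (2004).
\bibitem{CdV} Y.~Colin de Verdi\`ere, Ergodicit\'e et fonctions propres du laplacien, Commun.\ Math.\ Phys.\ 102 (1985).
\bibitem{DS} M.~Dimassi, J.~Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.
\bibitem{EP} M.~Eaton, M.~Perlman, Generating $O(n)$ with reflections, Pacific J.\ Math.\ 73 (1977).
\bibitem{FG} C.~Fermanian Kammerer, P.~G\'erard, Mesures semi-classiques et croisement de modes, Bull.\ Soc.\ Math.\ France 130 (2002).
\bibitem{FL} C.~Fermanian Kammerer, C.~Lasser, An Egorov theorem for avoided crossings of eigenvalue surfaces, Commun.\ Math.\ Phys.\ 353 (2017); arXiv:1605.03520.
\bibitem{Ha} G.~Hagedorn, Molecular propagation through electron energy level crossings, Mem.\ Amer.\ Math.\ Soc.\ 111 (1994).
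\bibitem{HJ} G.~Hagedorn, A.~Joye, Landau-Zener transitions through small electronic eigenvalue gaps in the Born-Oppenheimer approximation, Ann.\ Inst.\ H.\ Poincar\'e Phys.\ Th\'eor.\ 68 (1998).
\bibitem{HKC} E.~Haller, H.~K\"oppel, L.~Cederbaum, On the statistical behaviour of molecular vibronic energy levels, Chem.\ Phys.\ Lett.\ 101 (1983).
\bibitem{HMR} B.~Helffer, A.~Martinez, D.~Robert, Ergodicit\'e et limite semi-classique, Commun.\ Math.\ Phys.\ 109 (1987).
\bibitem{He} E.~Heller, Mode mixing and chaos induced by potential surface crossings, J.\ Chem.\ Phys.\ 92 (1990), 1718--1727.
\bibitem{JSS} D.~Jakobson, Y.~Safarov, A.~Strohmaier, The semiclassical theory of discontinuous systems and ray-splitting billiards, with an appendix by Y.~Colin de Verdi\`ere, Amer.\ J.\ Math.\ 137 (2015); arXiv:1301.6783.
\bibitem{JX} M.~Junge, Q.~Xu, Noncommutative maximal ergodic theorems, J.\ Amer.\ Math.\ Soc.\ 20 (2007).
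\bibitem{KDC} H.~K\"oppel, W.~Domcke, L.~Cederbaum, Multimode molecular dynamics beyond the Born-Oppenheimer approximation, Adv.\ Chem.\ Phys.\ 57 (1984).
\bibitem{LT} C.~Lasser, S.~Teufel, Propagation through conical crossings: an asymptotic semigroup, Comm.\ Pure Appl.\ Math.\ 58 (2005).
\bibitem{Sh} A.~Shnirelman, Ergodic properties of eigenfunctions, Uspekhi Mat.\ Nauk 29 (1974).
\bibitem{ST} H.~Spohn, S.~Teufel, Adiabatic decoupling and time-dependent Born-Oppenheimer theory, Commun.\ Math.\ Phys.\ 224 (2001).
\bibitem{TP} J.~Tully, R.~Preston, Trajectory surface hopping approach to nonadiabatic molecular collisions, J.\ Chem.\ Phys.\ 55 (1971).
\bibitem{Ze} S.~Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic surfaces, Duke Math.\ J.\ 55 (1987).
\bibitem{Ze2} S.~Zelditch, Quantum mixing, J.\ Funct.\ Anal.\ 140 (1996).
\bibitem{Zen} C.~Zener, Non-adiabatic crossing of energy levels, Proc.\ Roy.\ Soc.\ London A 137 (1932).
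\end{thebibliography}

\end{document}
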